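\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\SA}{\mathrm{SA}}

\begin{document}

\title[Growth of the von Neumann constant]{Riesz products and the growth
of the von Neumann constant for the Schur class over the polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_d(n)$ be the best constant in von Neumann's inequality for $d$
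commuting contractions and polynomials of degree at most $n$.  It is the
factor by which a Schur-class polynomial may have to be divided before it
has an Agler decomposition.  Hartz proved that
$C_d(n)=O((\log n)^{d-2})$.  We show that
$C_d(n)\ge(\log n)^{d-10-o(1)}$, which determines the exponent of growth
up to an additive constant independent of $d$.  For three contractions an
explicit construction gives $C_3(n)\ge c(\log n)^{1/4}$.  As applications
we obtain two-sided estimates for matrices of a given size and locate, to
the same accuracy, the smoothness which guarantees an Agler decomposition.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The Schur class over the polydisk $\D^d$ consists of the holomorphic
functions $s$ on $\D^d$ with $\|s\|_\infty\le1$.  When $d=1$, membership
can be recognized in three other ways: (1) $\|s(T)\|\le1$ for each strict
contraction $T$ on a Hilbert space, (2) the kernel
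$(1-s(z)\overline{s(w)})/(1-z\overline w)$ is positive, (3) $s$ is the
transfer function of a unitary colligation.  Agler \cite{Agler} found the
form in which these three conditions remain equivalent to each other in
several variables.  Put
$$
 \|s\|_{\SA}=\sup\{\|s(T)\|\colon T=(T_1,\dots,T_d)
 \text{ commuting strict contractions}\}.
$$
Then $\|s\|_{\SA}\le1$ exactly when there are positive kernels
$K_1,\dots,K_d$ giving an {\em Agler decomposition}
\begin{equation}\label{Agler}
 1-s(z)\overline{s(w)}=\sum_{j=1}^d(1-z_j\overline{w_j})K_j(z,w),
\end{equation}
and this in turn is equivalent to a transfer-function realization.  Such
functions form the {\em Schur-Agler class}.

Decompositions of the same kind exist over finitely connected planar
domains.  They are due to Dritschel and McCullough \cite{DM} for scalar
functions and to Ball and Guerra Huam\'an \cite{BG} for matrix functions.
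The latter paper, which was our starting point, passes through the
Herglotz class and linearly constrained measures, and relates the
difference between the two decompositions to the negative solution of the
spectral set problem \cite{AHR,DM}.  On a fixed planar domain of this type
the difference costs only a constant factor \cite{DP}.  Our concern is the
cost in the original setting \eqref{Agler}, as measured by
$$
 C_d(n)=\sup\{\|p\|_{\SA}\colon p\in{\mathbb C}[z_1,\dots,z_d],\
 \deg p\le n,\ \|p\|_\infty\le1\}.
$$

The inequalities of von Neumann and And\^o \cite{Ando} say that
$C_1(n)=C_2(n)=1$.  For $d\ge3$ the constant $1$ fails \cite{Var,CD}.  The
question whether $C_d(n)$ stays bounded in $n$ goes back to the 1970s (see
\cite{Dixon} and \cite[Chapter 1]{Pisier}), and a negative answer has just
appeared in the preprint \cite{New}.  In the other direction, sharpening
work of Daher and Pisier, Hartz obtained the following estimate.

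\begin{theorem}\label{T:Hartz}
{\rm (See \cite[Proposition 3.1]{Hartz}.)}  For each $d\ge2$ there is a
constant $c_d$ such that $C_d(n)\le c_d(\log n)^{d-2}$ for all $n\ge2$.
\end{theorem}

The proof applies And\^o's theorem to two of the operators and uses only
power boundedness of the remaining ones.  One might therefore expect that
a fuller use of contractivity would give a much smaller bound.  Our main
result is that it can lower the exponent by at most $8$, however large $d$
may be.

\begin{theorem}\label{T:main}
Let $d\ge3$ and $\eta>0$.  There is a $c>0$ such that, for all $n\ge2$,
\begin{align}
 C_d(n)&\ge c\,(\log n)^{d-10-\eta},\label{main1}\\
 C_d(n)&\ge c\,(\log n)^{\lfloor d/3\rfloor/4}.\label{main2}
\end{align}
Both bounds are attained with commuting contractive matrices of size at
most $n$.
\end{theorem}

Thus $C_d(n)$ lies between two positive powers of $\log n$ for every
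$d\ge3$, and the exponent is $d-O(1)$.  We know of no earlier lower bound
by a power of $\log n$ for any fixed $d$.  The proofs do not use
\cite{New}.  The exact exponent is left open (see Remark \ref{R:exact}).

The idea behind \eqref{main1} is as follows.  Divide the exponents into
$L^d$ boxes, with $L$ scales in each coordinate, where $L$ is nearly
$\log n$.  To each box we attach a probability density on the torus.  If
these densities are close to being mutually singular, the corresponding
functionals add up like a basis of $\ell^1$ against bounded analytic
functions, apart from one factor $L$.  We must then represent their sum by
commuting contractions at a cost $L^{O(1)}$, with exponent independent of
$d$.  This requires densities which are very singular in the ordinary
sense, but which the Herglotz-Agler class in any seven of the variables
can hardly distinguish from Lebesgue measure.  We obtain them as Riesz
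products whose factors are themselves counterexamples to von Neumann's
inequality.

Several ingredients have classical models.  Our operators are weighted
several-variable relatives of Foguel's operator \cite{Foguel}; for
commuting Foguel-Hankel tuples see \cite{Hartz}.  Passing from a space of
polynomials to its dual at the halfway point is the device of
\cite{Var,Dixon}, and Hartz and Wang \cite{HW} describe the Schur-Agler
norm through cyclic tuples and convex optimization.  In three variables we
use the Rudin-Shapiro recursion in the manner of Fournier \cite{Fournier}.
The exponents there were suggested by the lexicographic permutations with
short common subsequences considered in \cite{BBH}.

The sections are arranged in the following way.  Section \ref{S:prelim}
collects three general lemmas.  Section \ref{S:three} contains the explicit
example on the tridisk.  Section \ref{S:Herglotz} constructs the Riesz
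products, and Section \ref{S:Schur} uses them to prove the main estimate.
Section \ref{S:spectral} completes the proof of Theorem \ref{T:main} and
gives the consequences for spectral sets of matrices, for homogeneous
polynomials and for Agler decompositions of continuous functions.

\section{General theory of contractive forms}\label{S:prelim}

We write $[q]=\{1,\dots,q\}$ and let $e_1,\dots,e_d$ be the standard basis
of $\Z^d$.  Integrals and $L^p$-norms refer to normalized Haar measure on
$\T^d$.  For $E\subset\Z^d$, the projection $P_E$ retains the terms of a
trigonometric polynomial with exponents in $E$.  For a tuple $k$ of
positive integers, $z^{[k]}$ is the point $(z_1^{k_1},\dots,z_d^{k_d})$; an
integer $k$ stands for the constant tuple.  Constants implicit in
$\lesssim$ depend only on $d$ unless we say otherwise.

For nonempty $A\subset[d]$, let $\cP_A$ be the span of the monomials
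$z^\alpha$, $\alpha\in\Z^d$, with $\alpha_j\ge0$ for $j\in A$.  Thus
$\cP=\cP_{[d]}$ is the algebra of polynomials.  An {\em $A$-tuple} is a
$d$-tuple $T$ of commuting contractions with $T_j$ unitary for $j\notin A$,
so that $f(T)$ is defined for $f\in\cP_A$.  If $K$ is a positive
semidefinite Hermitian form on $\cP_A$, linear in the first variable, and
$Y$ is a bilinear form on $\cP_A$, we set $K(f)=K(f,f)$ and
$$
 \Delta_iK(f)=K(f)-K(z_if),\qquad Y_i(f,g)=Y(z_if,g)-Y(f,z_ig).
$$
All of our counterexamples come from the next lemma.

\begin{lemma}\label{L:glue}
Suppose that $\Delta_iK\ge0$ for $i\in A$, that $\Delta_iK=0$ for
$i\notin A$, that $Y(1,\cdot)=0$, and that
\begin{equation}\label{cross}
 |Y_i(f,g)|^2\le\Delta_iK(f)\,\Delta_iK(g)\qquad(f,g\in\cP_A,\ i\in[d]).
\end{equation}
Then there are an $A$-tuple $T$, acting on a space of dimension
$2\operatorname{rank}K$, and vectors $x,y$ with $\|x\|^2=\|y\|^2=K(1)$ such
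that, for $f\in\cP_A$,
$$
 \langle f(T)x,y\rangle=Y(f,1),\qquad
 \langle f(T)(x+y),x+y\rangle=2K(f,1)+Y(f,1).
$$
In particular $|Y(f,1)|\le K(1)\|f(T)\|$.
\end{lemma}

\begin{proof}
On pairs $(f,\xi)$, with $f\in\cP_A$ and $\xi$ a linear functional on
$\cP_A$, define
$$
 T_i(f,\xi)=\big(z_if,\ \xi(z_i\,\cdot)+Y_i(f,\cdot)\big).
$$
This map sends $(f,Y(f,\cdot)+\xi)$ to
$(z_if,Y(z_if,\cdot)+\xi(z_i\,\cdot))$, so the $T_i$ commute.  Let $\cH$ be
the Hilbert space determined by $K$, and view its dual $\cH'$ as a space of
functionals on $\cP_A$.  For $\xi\in\cH'$, \eqref{cross} and the
Cauchy-Schwarz inequality give
\begin{align*}
 |\xi(z_ig)+Y_i(f,g)|
 &\le\|\xi\|K(z_ig)^{1/2}+\Delta_iK(f)^{1/2}\Delta_iK(g)^{1/2}\\
 &\le(\|\xi\|^2+\Delta_iK(f))^{1/2}K(g)^{1/2}.
\end{align*}
Hence $\|T_i(f,\xi)\|^2\le K(z_if)+\|\xi\|^2+\Delta_iK(f)=\|(f,\xi)\|^2$,
and $T_i$ induces a contraction on $\cH\oplus\cH'$.  For $i\notin A$ we
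have $Y_i=0$, and $T_i$ is unitary.

Take $x=(1,0)$ and $y=(0,K(\cdot,1))$, so that
$\langle(f,\xi),x\rangle=K(f,1)$ and $\langle(f,\xi),y\rangle=\xi(1)$.  The
two identities follow from $f(T)x=(f,Y(f,\cdot))$ and
$f(T)y=(0,K(f\,\cdot,1))$.
\end{proof}

A {\em path} in $\Z_+^A$ is a finite sequence of points with
$\gamma^{r+1}=\gamma^r+e_{i_r}$, $i_r\in A$.  For a family
$a=(a_i)_{i\in A}$ of nonnegative functions on $\Z_+^A$, let
$\|a\|_{\rm path}$ be the supremum over all paths of
$\sum_ra_{i_r}(\gamma^r)$.  We shall repeatedly use the fact that a path
makes at most one step in direction $i$ from any given value of the $i$-th
coordinate.

\begin{lemma}\label{L:path}
If $\|a\|_{\rm path}<\infty$, there is a positive semidefinite form $K^a$
on $\cP_A$ for which the monomials are orthogonal,
$K^a(1)\le\|a\|_{\rm path}$, $\Delta_iK^a=0$ for $i\notin A$, and
$$
 \Delta_iK^a(f)\ge\sum_\alpha a_i(\alpha_A)|\widehat f(\alpha)|^2
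 \qquad(i\in A).
$$
If $A=[d]$ and all $a_i$ are supported in $[0,N)^d$, then $K^a$ vanishes on
the monomials with exponent outside $[0,N)^d$.
\end{lemma}

\begin{proof}
Let $w(\gamma)$ be the supremum of the same sums over paths starting at
$\gamma$.  Then $w(\gamma)\ge a_i(\gamma)+w(\gamma+e_i)$, and we take
$K^a(f)=\sum_\alpha w(\alpha_A)|\widehat f(\alpha)|^2$.
\end{proof}

We also need a matrix form of the Kahane-Salem-Zygmund inequality (compare
\cite[Chapter 6]{Kahane}).  Recall that, by Bernstein's inequality, a
trigonometric polynomial of degree at most $N$ in each variable attains at
least half of its supremum norm on a fixed grid of $O(N^d)$ points.

\begin{lemma}\label{L:signs}
Let $N\ge2$ and let $I\subset[N]$ have $q$ elements.  There are signs
$(\epsilon_t)_{t\in I^d}$ with the following property.  Let $[d]$ be the
disjoint union of possibly empty sets $J,J',M,Z$, and fix $t_Z\in I^Z$ and
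$w\in\T^M$.  Then the matrix
$$
 E=\Big[\sum_{t_M\in I^M}\epsilon_t\,w^{t_M}\Big]_{t_J\in I^J,\ t_{J'}\in I^{J'}}
$$
satisfies $\|E\|\lesssim q^{|M|/2}(q^{|J|}+q^{|J'|}+\log N)^{1/2}$.
\end{lemma}

\begin{proof}
Choose the signs independently at random.  For fixed unit vectors
$\xi,\xi'$ we have $\langle E\xi,\xi'\rangle=\sum\epsilon_tc_t$ with
$\sum|c_t|^2=q^{|M|}$.  By Hoeffding's inequality its modulus exceeds
$sq^{|M|/2}$ with probability at most $4e^{-s^2/4}$.  At the cost of a
factor $4$ we may restrict $w$ to a grid and $\xi,\xi'$ to
$\frac14$-nets of the unit spheres.  The logarithm of the total number of
choices, including those of the partition and of $t_Z$ with given $|J|$
and $|J'|$, is $O(q^{|J|}+q^{|J'|}+\log N)$.  A union bound completes the
proof.
\end{proof}

\section{A lacunary coefficient problem on the tridisk}\label{S:three}

We begin with a construction which uses only Lemmas \ref{L:glue} and
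\ref{L:path}.  The later sections follow the same pattern but do not depend
on it.

\begin{theorem}\label{T:three}
For each integer $q\ge1$ there are a polynomial $p$ in three variables, of
degree at most $4^{q^2}$ in each, and commuting contractive matrices
$T_1,T_2,T_3$ of size at most $2(4^{q^2}+1)^3$, such that
$$
 \|p\|_\infty\le1,\qquad\|p(T)\|\ge\frac{\sqrt q}{10e}.
$$
\end{theorem}

\begin{proof}
Let $\Lambda$ be the set of the $q^2$ exponents
$$
 \lambda(r,s)=\big(4^{q(r-1)+s},\ 4^{q(q-r)+s},\ 4^{qr+1-s}\big),
 \qquad r,s\in[q].
$$
Each coordinate of $\lambda\in\Lambda$ determines $\lambda$, and the product
$\lambda_2\lambda_3$ is constant.  We estimate the functional
$f\mapsto\sum_{\lambda\in\Lambda}\widehat f(\lambda)$ in two ways.

\smallskip
{\em The polynomial.}  For trigonometric polynomials $f_1,\dots,f_q$
bounded by $1$, put
$$
 \mathcal R(f_1,\dots,f_q)=e^{-1/2}\sum_{k\text{ odd}}(-1)^{(k-1)/2}q^{-k/2}
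 \sum_{j_1<\dots<j_k}f_{j_1}\overline{f_{j_2}}f_{j_3}\cdots
 \overline{f_{j_{k-1}}}f_{j_k}.
$$
This is $e^{-1/2}$ times the upper right entry of the ordered product of
the matrices
$\left[\begin{smallmatrix}1&f_j/\sqrt q\\-\overline{f_j}/\sqrt q&1
\end{smallmatrix}\right]$.  Each of them has norm at most $(1+1/q)^{1/2}$,
so $|\mathcal R|\le1$.  Define
$$
 p_r=\mathcal R(z^{\lambda(r,1)},\dots,z^{\lambda(r,q)}),\qquad
 p=\mathcal R(p_1,\dots,p_q).
$$
An alternating sum $x_1-x_2+\dots+x_k$ of a monotone sequence of odd length
lies between $x_1$ and $x_k$.  Hence the exponents of $p_r$ lie in the box
with opposite corners $\lambda(r,1)$ and $\lambda(r,q)$.  In each
coordinate the sides of these boxes are disjoint and move monotonically
with $r$.  The same observation now shows that $p$ is an analytic
polynomial of the stated degree.  Every term in its expansion has exponent
$\sum_\lambda c_\lambda\lambda$ with $c_\lambda\in\{0,\pm1\}$, and the first
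coordinate of this sum determines the $c_\lambda$.  Therefore
$\widehat p(\lambda)=1/(eq)$ on $\Lambda$, and
\begin{equation}\label{RS}
 \sum_{\lambda\in\Lambda}\widehat p(\lambda)=q/e.
\end{equation}

\smallskip
{\em The operators.}  Let $t_r=2\cdot4^{q(r-1)}$.  Then
$t_r\le\lambda_1(r,s)/2$, while $t_r>\lambda_1(r',s)$ if $r'<r$.  Suppose
that $\alpha,\beta\in\Z_+^3$ and $\alpha+\beta=\lambda(r,s)$.  Call an index
$j\in\{2,3\}$ {\em late} if $\alpha_j\ge\beta_j$.  Put
$Y(z^\alpha,z^\beta)=1$ in each of the following three cases: both indices
are late; only $2$ is late and $\alpha_1\ge t_r$; only $3$ is late and
$\beta_1<t_r$.  On all other pairs of monomials put $Y=0$.  Then
$Y(1,\cdot)=0$ and $Y(f,1)=\sum_{\Lambda}\widehat f(\lambda)$.

For $\lambda=\lambda(r,s)$, let $R_i(\lambda)$ and $S_i(\lambda)$ be the
sets of $\gamma$ with $0\le\gamma\le\lambda$ which satisfy the conditions in
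the following table, where $H_j=\{\lambda_j/2-1,\lambda_j/2\}$.
$$
\begin{array}{c|l|l}
 i&R_i(\lambda)&S_i(\lambda)\\ \hline
 1&\gamma_1=t_r-1,\ \ \gamma_2\ge\lambda_2/2
  &\gamma_1=\lambda_1-t_r,\ \ \gamma_3\ge\lambda_3/2\\
 2&\gamma_2\in H_2,\ \ \gamma_3\ge\lambda_3/2
  &\gamma_2\in H_2,\ \ \gamma_1\ge t_r\\
 3&\gamma_3\in H_3,\ \ \gamma_2\ge\lambda_2/2
  &\gamma_3\in H_3,\ \ \gamma_1\ge\lambda_1/2
\end{array}
$$
If $Y_i(z^\alpha,z^\beta)\ne0$, then its modulus is $1$ and
$\alpha+\beta+e_i=\lambda\in\Lambda$.  We claim that one of $\alpha,\beta$
lies in $R_i(\lambda)$ and the other in $S_i(\lambda)$.  Indeed:
\begin{itemize}
\item If $i=1$, then either only $2$ is late and $\alpha_1=t_r-1$, or only
$3$ is late and $\beta_1=t_r-1$.
\item If $i=2$, then $\alpha_2+1=\beta_2=\lambda_2/2$.  Either $3$ is not
late and $\alpha_1\ge t_r$, or $3$ is late and $\beta_1\ge t_r$.
\item If $i=3$, then $\alpha_3+1=\beta_3=\lambda_3/2$.  Either $2$ is not
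late and $\beta_1<t_r$, or $2$ is late and $\alpha_1<t_r$.
\end{itemize}
For fixed $\lambda$ and $i$, each of $\alpha,\beta$ determines the other.
The Cauchy-Schwarz inequality thus gives \eqref{cross} for $K=K^a$, where
$$
 a_i=\sum_{\lambda\in\Lambda}\big(q^{1/2}{\bf 1}_{R_i(\lambda)}
 +q^{-1/2}{\bf 1}_{S_i(\lambda)}\big).
$$

It remains to count the steps in direction $i$ which a path can make from
these sets.  Let $\gamma\le\gamma'$ lie in sets of the same type, belonging
to $\lambda=\lambda(r,s)$ and $\lambda'=\lambda(r',s')$.  For $R_2$ and
$R_3$ we get $\lambda_2\le\lambda_2'$ and $\lambda_3\le\lambda_3'$, so
$\lambda=\lambda'$.  For $R_1$ and $S_2$ we get $r\le r'$ and
$\lambda_2\le\lambda'_2$, so $r=r'$.  In the case of $R_1$ there is then
only one step, and its second coordinate determines $\lambda$.  For $S_1$
and $S_3$ we get $\lambda_1\le\lambda_1'$ and $\lambda_3\le\lambda_3'$, so
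each $r$ occurs with at most one $s$.  The counts for $R_1,R_2,R_3$ are
therefore at most $1,2,2$, and those for $S_1,S_2,S_3$ at most $q,2q,2q$.
Hence $\|a\|_{\rm path}\le10\sqrt q$.  Lemma \ref{L:glue} and \eqref{RS}
give $q/e\le10\sqrt q\,\|p(T)\|$.
\end{proof}

\section{Riesz products and the Herglotz-Agler class}\label{S:Herglotz}

The Herglotz-Agler class consists of the functions $f$ for which
$\operatorname{Re}f(T)\ge0$ for all commuting strict contractions $T$.  We
work with the dual notion of positivity, and let the variables outside a
set $A$ act as parameters.

\begin{definition}\label{D:pos}
A real trigonometric polynomial $\kappa$ is {\em $A$-positive} if there are
an $A$-tuple $T$ and a vector $x$ such that
$\int f\kappa=\langle f(T)x,x\rangle$ for all $f\in\cP_A$.
\end{definition}

Nonnegative trigonometric polynomials are $A$-positive.  The $A$-positive
polynomials form a convex cone, as one sees from direct sums, and this cone
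is invariant under rotations of $\T^d$.  It is also stable under the
following change of scale.

\begin{lemma}\label{L:induce}
Let $\kappa$ be $A$-positive and let $k$ be a $d$-tuple of positive
integers.
\begin{enumerate}
\item If $\nu\in\cP$ has degree less than $k_j$ in $z_j$ for each $j$, then
$|\nu(z)|^2\kappa(z^{[k]})$ is $A$-positive.
\item There are an $A$-tuple $S$ and a vector $v$ such that
$$
 \langle f(S)v,g(S)v\rangle=\int f\,\overline g\,\kappa(z^{[k]})
$$
whenever $f,g\in\cP$ and $g$ has degree less than $k_j$ in $z_j$ for each
$j\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ on $\cH$ and $x$ represent $\kappa$.  Let $(\delta_t)$ be the
standard basis of $\ell^2(\prod_j\{0,\dots,k_j-1\})$.  On the tensor product
of these spaces define
$$
 S_j(\xi\otimes\delta_t)=
 \begin{cases}\xi\otimes\delta_{t+e_j}&\text{if }t_j<k_j-1,\\
 T_j\xi\otimes\delta_{t-(k_j-1)e_j}&\text{if }t_j=k_j-1.\end{cases}
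$$
This is an $A$-tuple, and
$S^\alpha(\xi\otimes\delta_t)=T^\gamma\xi\otimes\delta_{t'}$ when
$\alpha_j+t_j=k_j\gamma_j+t_j'$ for all $j$.  Consequently
$$
 \langle f(S)(x\otimes\delta_t),x\otimes\delta_{t'}\rangle
 =\int f\,z^{t-t'}\kappa(z^{[k]})\qquad(f\in\cP_A).
$$
For (1), use the vector $x\otimes\sum_t\widehat\nu(t)\delta_t$.  For (2),
take $v=x\otimes\delta_0$.  A monomial of $g$ has the form $z^\beta z^{t'}$
with $\beta_A=0$ and $0\le t_j'<k_j$.  Since $S^\beta$ is unitary, the
assertion follows from the last display applied to $z^{-\beta}f$.
\end{proof}

Next we construct one factor of the Riesz product.  The point of the
estimates is that $\delta$ is small compared with the {\em square} of
$\|h\|_1$.

\begin{proposition}\label{P:factor}
Let $d\ge7$ and $\ell\ge2$.  There are a real trigonometric polynomial $h$
and a number $\delta>0$ with
$$
 \int h=0,\qquad\|h\|_\infty\le\tfrac12,\qquad
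 \|h\|_1\gtrsim\ell^{-1/2},\qquad\delta\lesssim\ell^{-3/2},
$$
such that $\delta-h$ is $A$-positive for every $A\subset[d]$ with $|A|=7$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:signs} to $I=\{4,4^2,\dots,4^\ell\}$ and put
$F=\sum_{t\in I^d}\epsilon_tz^t$.  The choice $M=[d]$ shows that
$\|F\|_\infty\le D$, where $D$ is a constant times $\ell^{(d+1)/2}$.  Let
$h=(F+\overline F)/(4D)$.  A sum of two elements of $I$ determines the
summands up to order, so $\|F\|_4^4\le(2\ell^2)^d$.  Since
$\|F+\overline F\|_2^2=2\ell^d$, H\"older's inequality gives
$\|F+\overline F\|_1\gtrsim\ell^{d/2}$, that is,
$\|h\|_1\gtrsim\ell^{-1/2}$.

Fix $A$ with $|A|=7$.  Let $u(\alpha,\beta)$ be $1$ if $\alpha_j\ge\beta_j$
for at least four $j\in A$, and $0$ otherwise.  Define a bilinear form on
$\cP_A$ by
$$
 Y(z^\alpha,z^\beta)=-\frac{u(\alpha,\beta)}{4D}\int z^{\alpha+\beta}\,\overline F.
$$
Then $Y(1,\cdot)=0$ and $Y_i=0$ for $i\notin A$.  Also $Y(f,1)=-\int fh$,
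because $\int fF=0$ for $f\in\cP_A$.

Let $i\in A$.  Regard $f$, $g$ and $F$ as polynomials in $z_A$, with
coefficients $f_\alpha(w)$, $g_\beta(w)$ and $F_t(w)$ depending on the other
variables $w$.  Then $-4D\,Y_i(f,g)$ is the integral over $w$ of
$$
 \sum f_\alpha(w)\,g_\beta(w)\,\overline{F_t(w)}.
$$
Here the sum extends over $\alpha,\beta\in\Z_+^A$ such that
$t=\alpha+\beta+e_i\in I^A$, $\alpha_i+1=\beta_i=t_i/2$, and the set
$J=\{j\in A\setminus\{i\}\colon\alpha_j\ge\beta_j\}$ has three elements.
Fix $J$ and put $J'=A\setminus(J\cup\{i\})$.  Group the terms according to
the value of $(t_i,\beta_J,\alpha_{J'})$.  Within one group, $\alpha$ is
indexed by those $t_J$ with $t_j\ge2\beta_j$ on $J$, and $\beta$ is indexed
by those $t_{J'}$ with $t_j>2\alpha_j$ on $J'$.  The group is therefore a
bilinear form given by the conjugate of a submatrix of the matrix $E$ of
Lemma \ref{L:signs}, with $Z=\{i\}$ and $M=[d]\setminus A$.  Its norm is
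$O(\ell^{(d-7)/2}\ell^{3/2})$.

The intervals $[t/2,t]$, $t\in I$, are disjoint.  Hence each $\alpha$, and
likewise each $\beta$, occurs in at most one group.  We apply the
Cauchy-Schwarz inequality over the groups and over $w$, and sum over $J$.
This gives \eqref{cross} for $K=K^a$, where $a_i(\gamma)$ is a constant
times $\ell^{(d-4)/2}/D\lesssim\ell^{-5/2}$ if
$\gamma_i\in\{t/2-1,t/2\}$ for some $t\in I$, and is $0$ otherwise.  A path
makes at most $14\ell$ steps of nonzero weight, so
$K(1)\lesssim\ell^{-3/2}$.  Since $K(f,1)=K(1)\int f$, Lemma \ref{L:glue}
shows that $2K(1)-h$ is $A$-positive.  Let $\delta$ be the largest of these
numbers $2K(1)$ as $A$ varies.
\end{proof}

We shall use the fact that a strictly positive trigonometric polynomial on
$\T^d$ is a finite sum of squared moduli of analytic polynomials
\cite{Dritschel}.

\begin{theorem}\label{T:Riesz}
Let $d\ge7$ and $\eta>0$.  There is a constant $C=C(d,\eta)$ with the
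following property.  For each integer $L\ge2$ there are an integer $W$ with
$2\le W\le L^C$, a number $\Gamma$ with $1\le\Gamma\le L^\eta$, and
trigonometric polynomials $\pi$ and $\mu=\sum_s|\nu_s|^2$ (a finite sum,
with $\nu_s\in\cP$) such that:
\begin{enumerate}
\item $\mu$, $\pi$ and all $\nu_s$ have exponents in $[-W,W]^d$, and
$\mu\le W$;
\item $0\le\pi\le1$, $\int\pi\le L^{-d}$ and $\int\pi\mu\ge\frac12$;
\item $\Gamma-\mu$ is $A$-positive whenever $|A|=7$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $h$ and $\delta$ from Proposition \ref{P:factor}.  There is a real
trigonometric polynomial $\tau$ with $|\tau|\le1$, $\int\tau=0$ and
$\theta:=\int\tau h\ge\|h\|_1/4$: take a Fej\'er mean of the sign of $h$,
subtract its mean and divide by $2$.  As $\delta/\theta^2\lesssim\ell^{-1/2}$,
we can fix $\ell$ so that $16d\,\delta/\theta^2\le\eta$.  Write
$1+h=\sum_j|q_j|^2$ with $q_j\in\cP$, and fix an integer $b\ge2$ greater
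than twice the degree, in each variable, of $h$, $\tau$ and all $q_j$.
These choices do not depend on $L$.

Let $R=\lceil8d\,\theta^{-2}\log L\rceil$, $W=b^R$ and
$\Gamma=(1+\delta)^R$.  Since $R\le16d\,\theta^{-2}\log L$, both $W$ and
$\Gamma$ have the required size.  With $h_r(z)=h(z^{[b^r]})$ and
$\tau_r(z)=\tau(z^{[b^r]})$, put
$$
 \mu=\prod_{r=0}^{R-1}(1+h_r),\qquad
 \pi=\sum_\sigma\prod_{r=0}^{R-1}\frac{1+\sigma_r\tau_r}2,
$$
where $\sigma$ runs over the sequences of signs with
$\sum_r\sigma_r\ge\theta R/2$.  The $\nu_s$ are the products
$\prod_rq_{j_r}(z^{[b^r]})$.  Then (1) holds, and $0\le\pi\le1$.

If trigonometric polynomials $G_r$ have degree less than $b$ in each
variable, then $\int\prod_rG_r(z^{[b^r]})=\prod_r\int G_r$.  Hence $\int\pi$
is the probability that a sum of $R$ independent signs of mean $0$ is at
least $\theta R/2$, and $\int\pi\mu$ is the same probability for signs of
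mean $\theta$.  By Hoeffding's inequality, both $\int\pi$ and
$1-\int\pi\mu$ are at most $e^{-\theta^2R/8}\le L^{-d}$.  This proves (2).

Finally, there is the telescoping identity
$$
 \Gamma-\mu=\sum_{r=0}^{R-1}(1+\delta)^{R-1-r}\,(\delta-h_r)
 \prod_{r'<r}(1+h_{r'}).
$$
The product over $r'<r$ is a sum of squared moduli of polynomials of degree
less than $b^r$ in each variable.  By Lemma \ref{L:induce}(1) every term on
the right is $A$-positive, and (3) follows.
\end{proof}

\begin{remark}
If the tuple representing $\Gamma-\mu$ had a commuting unitary dilation,
then $\mu/\Gamma$ would be dominated by a probability measure annihilating
the nonconstant monomials of $\cP_A$.  Condition (3) is thus an
operator-theoretic substitute for domination by a linearly constrained
measure of the sort studied in \cite{BG}, here with infinitely many
constraints.
\end{remark}

\section{The Schur-Agler class over the polydisk}\label{S:Schur}

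Each copy of $\mu$ will be multiplied by a rapidly oscillating polynomial.
The next lemma says that the Hankel form of this polynomial is small when
each of its two arguments has a narrow spectrum in several variables.

\begin{lemma}\label{L:Hankel}
For $Q\ge2$ there is a polynomial $\psi=Q^{-d/2}\sum_{t\in[Q]^d}\pm z^t$
with $\|\psi\|_\infty\lesssim\sqrt{\log Q}$ and with the following property.
Let $H$ be a $d$-tuple of positive integers, let $J,J'\subset[d]$ be
disjoint, and let $F,G$ be trigonometric polynomials.  Suppose that the
exponents of $z_j$ in $F$ lie among $H_j$ consecutive integers for each
$j\in J$, and that the same holds for $G$ for each $j\in J'$.  Then
$$
 \Big|\int FG\,\overline{\psi(z^{[H]})}\Big|\lesssim
 \sqrt{\log Q}\ Q^{-\min(|J|,|J'|)/2}\,\|F\|_2\|G\|_2.
$$
\end{lemma}

\begin{proof}
Take the signs from Lemma \ref{L:signs} with $I=[Q]$.  The bound on
$\|\psi\|_\infty$ is the case $M=[d]$.  Now let $M=[d]\setminus(J\cup J')$
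and fix $z_M$.  Index the Fourier coefficients in the remaining variables
by $\Z^J\times\Z^{J'}$.  The integral over those variables equals
$$
 Q^{-d/2}\sum_{\alpha,\beta}\ \sum_{t_J,t_{J'}}\overline{E(t_J,t_{J'})}\,
 \widehat F(\alpha,Ht_{J'}-\beta)\,\widehat G(Ht_J-\alpha,\beta),
$$
where $E$ is the matrix of Lemma \ref{L:signs} with $w=(z_j^{H_j})_{j\in M}$,
products with $H$ are taken coordinatewise, and $\alpha\in\Z^J$ and
$\beta\in\Z^{J'}$ range over the given intervals.  The maps
$(t_J,\alpha)\mapsto Ht_J-\alpha$ and $(t_{J'},\beta)\mapsto Ht_{J'}-\beta$
are injective.  We bound the inner sum using $\|E\|$, and then apply the
Cauchy-Schwarz inequality in $(\alpha,\beta)$ and in $z_M$.  The result is
$Q^{-d/2}\sup_w\|E\|\,\|F\|_2\|G\|_2$, and Lemma \ref{L:signs} gives the
assertion.
\end{proof}

We can now prove the central estimate of the paper.  For the rest of this
section implicit constants may depend on $d$ and $\eta$.

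\begin{theorem}\label{T:high}
Let $d\ge7$ and $\eta>0$.  For each integer $L\ge d$ there are a nonzero
polynomial $p$ and a $d$-tuple $T$ of commuting contractive matrices such
that
$$
 \|p(T)\|\gtrsim L^{d-10-\eta}(\log L)^{-2}\,\|p\|_\infty.
$$
The degree of $p$ and the size of $T$ are at most $\exp(O(L\log L))$.
\end{theorem}

\begin{proof}
Take $\mu,\pi,\nu_s,W,\Gamma$ from Theorem \ref{T:Riesz}, and take $\psi$
from Lemma \ref{L:Hankel} with $Q=L^2$.  Put $B=8(Q+1)W^2$, so that
$\log B\lesssim\log L$.  To each $\lambda\in[L]^d$ we attach the scales
$$
 k_j=B^{\lambda_j},\qquad m_j=W^2k_j,\qquad
 N_j=4(Q+1)m_j=\tfrac12Bk_j,\qquad\rho_j=e^{-1/N_j}.
$$
Their dependence on $\lambda$ is suppressed in the notation.  We write
$f^\rho(z)=f(\rho_1z_1,\dots,\rho_dz_d)$.  With points
$\omega_\lambda\in\T^d$ still to be chosen, put
$$
 \mu_\lambda(z)=\mu(\omega_\lambda z^{[k]}),\quad
 \pi_\lambda(z)=\pi(\omega_\lambda z^{[k]}),\quad
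 \nu_{\lambda,s}(z)=\nu_s(\omega_\lambda z^{[k]}),\quad
 \psi_\lambda(z)=\psi(z^{[4m]}).
$$
In the first three functions the exponent of $z_j$ has modulus at most
$Wk_j$.  Hence the exponents of $\pi_\lambda\psi_\lambda$ and
$\mu_\lambda\psi_\lambda$ lie in $\prod_j[k_j,Bk_j)$.  These boxes are
disjoint for distinct $\lambda$.

\smallskip
{\bf Step 1: the polynomial and the functional.}  Define
$$
 p=\sum_\lambda\pi_\lambda\psi_\lambda\in\cP,\qquad
 \Phi(f)=\sum_\lambda\int f^\rho\,\mu_\lambda\overline{\psi_\lambda}.
$$
Choose the $\omega_\lambda$ independently and uniformly.  For fixed $z$ the
$L^d$ numbers $\pi_\lambda(z)$ are independent, lie in $[0,1]$ and have mean
at most $L^{-d}$.  So $\exp\sum_\lambda\pi_\lambda(z)$ has mean at most
$e^2$, and $\sum_\lambda\pi_\lambda(z)\ge t$ with probability at most
$e^{2-t}$.  A union bound over a grid of $O(B^{d(L+1)})$ points yields a
choice with $\|\sum_\lambda\pi_\lambda\|_\infty\lesssim L\log L$.  We fix
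such a choice.  Then
\begin{equation}\label{psup}
 \|p\|_\infty\lesssim L(\log L)^{3/2}.
\end{equation}
By the disjointness of the boxes, and because $Wk_j<2m_j$, the term of
$\Phi(p)$ with index $\lambda$ is
$$
 \Big(Q^{-d}\sum_{t\in[Q]^d}\rho^{4mt}\Big)
 \Big(\sum_\gamma\rho^\gamma\,\widehat{\pi_\lambda}(\gamma)\,
 \overline{\widehat{\mu_\lambda}(\gamma)}\Big).
$$
The first factor is at least $e^{-d}$.  In the second,
$|\rho^\gamma-1|\le d/(QW)$, while $\|\pi\|_2\|\mu\|_2\le W$.  That factor
therefore differs from $\int\pi\mu\ge\frac12$ by at most $d/Q\le\frac17$.
We conclude that
\begin{equation}\label{Phip}
 |\Phi(p)|\gtrsim L^d.
\end{equation}

\smallskip
{\bf Step 2: a Hermitian form for each box.}  Fix $\lambda$.  In this step
$A$ ranges over the seven-element subsets of $[d]$.  Define subsets of
$\Z_+^d$ by
\begin{gather*}
 \cB=\{\alpha\colon\alpha_j<2N_j\text{ for all }j\},\qquad
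 D_A=\{\alpha\colon\alpha_j<k_j\text{ for all }j\in A\},\\
 D=\bigcup_AD_A,\qquad U=\Z_+^d\setminus D,\qquad
 Z_{\lambda,i}=\{\alpha\in\cB\cap D\colon\alpha+e_i\in U\}.
\end{gather*}
A point of $Z_{\lambda,i}$ lies in exactly one $D_A$.  This $A$ contains
$i$, and $\alpha_i=k_i-1$.

Apply Lemma \ref{L:induce}(2) to the $A$-positive polynomial
$\Gamma-\mu(\omega_\lambda z)$.  With the resulting $S$ and $v$, put
$$
 G_A(f,g)=\int f\,\overline g\,\mu_\lambda+\langle f(S)v,g(S)v\rangle
 \qquad(f,g\in\cP).
$$
Then
\begin{equation}\label{GA}
\begin{gathered}
 G_A(z_if)\le G_A(f),\qquad\int|f|^2\mu_\lambda\le G_A(f),\\
 G_A(f,g)=\Gamma\int f\,\overline g\quad\text{if }g=P_{D_A}g.
\end{gathered}
\end{equation}
Call a family $(f_A)$ of polynomials {\em admissible for $f$} if
$P_{D_A}f_A=0$ for each $A$ and $P_{\cB}(\sum_Af_A-P_Uf^\rho)=0$.  For
example, one $f_A$ may be $P_Uf^\rho$ and the others $0$.  Let
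$$
 K_\lambda(f)=\inf\Big\{\sum_AG_A(f_A)\colon(f_A)\text{ admissible for }f\Big\}.
$$
This is the square of a quotient of a Hilbertian seminorm, composed with a
linear map, and so it comes from a positive semidefinite form.  It vanishes
at $1$ and at all monomials with exponent outside $\cB$.

Let $(f_A)$ be admissible for $f$ and put
$g_A=P_{Z_{\lambda,i}\cap D_A}f^\rho$.  The set $U$ and the complements of
$\cB$ and $D_A$ are stable under addition of $e_i$.  It follows that the
family $(\rho_iz_i(f_A+g_A))$ is admissible for $z_if$.  By \eqref{GA},
$G_A(f_A+g_A)=G_A(f_A)+\Gamma\|g_A\|_2^2$.  Therefore
$K_\lambda(z_if)\le\rho_i^2K_\lambda(f)+\Gamma\|P_{Z_{\lambda,i}}f\|_2^2$.
Since $1-\rho_i^2\ge1/N_i$, we obtain
\begin{equation}\label{defect}
 \Delta_iK_\lambda(f)\ge N_i^{-1}K_\lambda(f)
 -\Gamma\|P_{Z_{\lambda,i}}f\|_2^2.
\end{equation}

For $J\subset[d]\setminus\{i\}$ put
\begin{align*}
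 \Omega_{i,J}&=\{\gamma\in\Z^d\colon\gamma_j<N_j\text{ for all }j,\ \
 \gamma_j>m_j\text{ for }j\notin J\cup\{i\}\},\\
 V_{\lambda,i,J}&=\{\alpha\in\cB\colon\alpha_j\ge k_j
 \text{ for }j\notin J\cup\{i\}\}.
\end{align*}
We claim that
\begin{equation}\label{dom}
 \sum_s\|P_{\Omega_{i,J}}(\nu_{\lambda,s}f^\rho)\|_2^2\lesssim
 K_\lambda(f)+\Gamma\|P_{V_{\lambda,i,J}}f\|_2^2,
\end{equation}
and that the same holds with $\overline{\nu_{\lambda,s}}$ in place of
$\nu_{\lambda,s}$.  Multiplication by either function moves the $j$-th
exponent by at most $Wk_j$.  So only the terms of $f^\rho$ with exponent in
$V=V_{\lambda,i,J}\subset\cB$ contribute on the left.  We may thus replace
$f^\rho$ by $\sum_Af_A+P_{D\cap V}f^\rho$, where $(f_A)$ is any admissible
family.  Split $P_{D\cap V}f^\rho$ into pieces $f'_A$ with disjoint spectra
and with $f'_A=P_{D_A}f'_A$.  Since
$\sum_s|\nu_{\lambda,s}|^2=\mu_\lambda$, the left side of \eqref{dom} is at
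most a constant times
$$
 \sum_A\int(|f_A|^2+|f_A'|^2)\mu_\lambda
 \le\sum_AG_A(f_A)+\Gamma\sum_A\|f'_A\|_2^2,
$$
where we used \eqref{GA}.  This proves the claim.

\smallskip
{\bf Step 3: a bilinear form for each box.}  Keep $\lambda$ fixed.  Let
$\chi_j$ be $1$ on $(-\infty,m_j]$, $0$ on $[2m_j,\infty)$ and linear in
between.  Given $\alpha,\beta\in\Z^d$, form two random subsets of $[d]$ by
putting $j$ in the first with probability $\chi_j(\alpha_j)$ and in the
second with probability $\chi_j(\beta_j)$, all choices being independent.
Let $u(\alpha,\beta)$ be the probability that the first set has no more
elements than the second.  Define bilinear forms, on trigonometric
polynomials and on $\cP$ respectively, by
$$
 X(z^\alpha,z^\beta)=u(\alpha,\beta)\int z^{\alpha+\beta}\,\overline{\psi_\lambda},
 \qquad
 Y^\lambda(f,g)=\sum_sX(\nu_{\lambda,s}f^\rho,\ \overline{\nu_{\lambda,s}}\,g^\rho).
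$$
If $\alpha+\beta$ is an exponent of $\psi_\lambda$, then
$\alpha_j+\beta_j\ge4m_j$, and so
\begin{equation}\label{excl}
 \chi_j(\alpha_j)\chi_j(\beta_j)=0\qquad(j\in[d]).
\end{equation}
For such pairs $u(\alpha,\beta)=0$ when $\alpha\le m$, and
$u(\alpha,\beta)=1$ when $\beta\le m$.  Hence
\begin{equation}\label{ends}
 Y^\lambda(1,\cdot)=0,\qquad
 Y^\lambda(f,1)=\int f^\rho\,\mu_\lambda\overline{\psi_\lambda}.
\end{equation}

Fix $i$.  For $J\subset[d]\setminus\{i\}$ put
$$
 c_J(\gamma)=\prod_{j\in J}\chi_j(\gamma_j)
 \prod_{j\notin J\cup\{i\}}(1-\chi_j(\gamma_j)),\qquad
 \varphi(t)=\chi_i(t)-\chi_i(t+1),
$$
so that $|\varphi|\le1/m_i$.  Condition on the parts $J$ and $J'$ of the two
random sets which lie outside $\{i\}$.  Under \eqref{excl} these are
disjoint.  The conditional value of $u(\alpha,\beta)$ is $1$ if $|J|<|J'|$,
is $1-\chi_i(\alpha_i)$ if $|J|=|J'|$, is $\chi_i(\beta_i)$ if
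$|J|=|J'|+1$, and is $0$ otherwise.  Thus, when $\alpha+\beta+e_i$ is an
exponent of $\psi_\lambda$,
\begin{multline*}
 u(\alpha+e_i,\beta)-u(\alpha,\beta+e_i)\\
 =\sum_{|J|=|J'|}\varphi(\alpha_i)c_J(\alpha)\,c_{J'}(\beta)
 +\sum_{|J|=|J'|+1}c_J(\alpha)\,\varphi(\beta_i)c_{J'}(\beta),
\end{multline*}
where both sums run over disjoint pairs.

Let $F$ and $G$ be trigonometric polynomials all of whose exponents are at
least $-m$.  Their terms with $\gamma_j\ge N_j$ for some $j$ do not
contribute to $X_i(F,G)$, because $N_j-m_j>4Qm_j$.  By the last display,
$X_i(F,G)$ is therefore a sum, over the pairs $(J,J')$ occurring there, of
integrals
$$
 m_i^{-1}\int z_i\,F_1G_1\,\overline{\psi_\lambda}.
$$
Here $F_1$ and $G_1$ arise from $P_{\Omega_{i,J}}F$ and $P_{\Omega_{i,J'}}G$
by multiplying the coefficients by numbers of modulus at most $1$.  The
exponents of $z_j$ lie in $[-m_j,2m_j)$, in $F_1$ for $j\in J$ and in $G_1$
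for $j\in J'$.  So Lemma \ref{L:Hankel} applies with $H=4m$.  The gain it
supplies is
$$
 Q^{-|J'|/2}=L^{-|J'|}\le L^{(1-|J|)/2}L^{(1-|J'|)/2}.
$$
Now
$Y^\lambda_i(f,g)=\rho_i\sum_sX_i(\nu_{\lambda,s}f^\rho,\overline{\nu_{\lambda,s}}g^\rho)$.
We sum over $s$ by the Cauchy-Schwarz inequality, use \eqref{dom}, and note
that $N_i/m_i\lesssim L^2$.  This gives
\begin{equation}\label{local}
 |Y^\lambda_i(f,g)|\lesssim L^2\sqrt{\log L}\
 \cE_{\lambda,i}(f)^{1/2}\cE_{\lambda,i}(g)^{1/2},
\end{equation}
where
$$
 \cE_{\lambda,i}(f)=\frac1{N_i}\Big(K_\lambda(f)
 +\Gamma\sum_{J\subset[d]\setminus\{i\}}L^{1-|J|}
 \|P_{V_{\lambda,i,J}}f\|_2^2\Big).
$$

\smallskip
{\bf Step 4: summation over the boxes.}  Recall that
$N_i=B^{\lambda_i+1}/2$, and define
$$
 a_i=\Gamma\sum_\lambda{\bf 1}_{Z_{\lambda,i}}
 +\Gamma\sum_{J\subset[d]\setminus\{i\}}L^{1-|J|}
 \sum_\lambda\frac2{B^{\lambda_i+1}}{\bf 1}_{V_{\lambda,i,J}}.
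$$
To estimate $\|a\|_{\rm path}$, observe that the condition
$k_j\le\alpha_j<2N_j$ determines $\lambda_j$ from $\alpha_j$.

If $\alpha\in Z_{\lambda,i}\cap D_A$, then $\lambda_j$ is determined in this
way for $j\notin A$, and $\lambda_i$ is determined by
$\alpha_i=B^{\lambda_i}-1$.  Only six coordinates of $\lambda$ remain free.
So $\sum_\lambda{\bf 1}_{Z_{\lambda,i}}\lesssim L^6$, and this sum is
nonzero for at most $L$ values of $\alpha_i$.  The first part of $a_i$ thus
contributes $O(\Gamma L^7)$ along a path.

If $\alpha\in V_{\lambda,i,J}$, then $\lambda_j$ is determined for
$j\notin J\cup\{i\}$.  The term of $a_i(\alpha)$ with index $J$ is
therefore at most
$$
 \Gamma L\sum_{r=1}^L\frac2{B^{r+1}}\,{\bf 1}_{[0,B^{r+1})}(\alpha_i),
$$
and it contributes at most $2\Gamma L^2$ along a path.  Altogether
$\|a\|_{\rm path}\lesssim\Gamma L^7$.

Put $K=K^a+\sum_\lambda K_\lambda$ and $Y=\sum_\lambda Y^\lambda$.  Then
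$K(1)\lesssim\Gamma L^7$.  By Lemma \ref{L:path} and \eqref{defect},
$$
 \Delta_iK\ge\sum_\lambda\cE_{\lambda,i}\ge0.
$$
By \eqref{local} and the Cauchy-Schwarz inequality, \eqref{cross} holds
once $K$ is multiplied by a constant times $L^2\sqrt{\log L}$.  By
\eqref{ends} we have $Y(1,\cdot)=0$ and $Y(\cdot,1)=\Phi$.  Lemma
\ref{L:glue} now provides commuting contractions $T$ with
$$
 |\Phi(p)|\lesssim L^{9+\eta}\sqrt{\log L}\ \|p(T)\|.
$$
Together with \eqref{psup} and \eqref{Phip} this is the required
inequality.  Finally, $K$ vanishes on the monomials with exponent outside
$[0,B^{L+1})^d$.  So $T$ has size at most $2B^{d(L+1)}$, while
$\deg p\le dB^{L+1}$.
\end{proof}

\section{The spectral set problem for the polydisk}\label{S:spectral}

We first assemble the two constructions.

\begin{proof}[Proof of Theorem \ref{T:main}]
Since $C_d(n)\ge1$, it suffices to treat large $n$, and in \eqref{main1} we
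may assume that $d\ge11$.  Apply Theorem \ref{T:high} with $\eta/2$ in place
of $\eta$ and with $L=\lfloor c'\log n/\log\log n\rfloor$.  If $c'$ is small
enough, the degree and the size are at most $n$.  The powers of
$\log\log n$ are absorbed by $(\log n)^{\eta/2}$, and \eqref{main1}
follows.

For \eqref{main2}, multiply $\lfloor d/3\rfloor$ copies of the polynomial of
Theorem \ref{T:three}, in disjoint triples of variables.  Evaluate the
product on the tensor product of the corresponding triples of matrices,
with any remaining operators equal to $0$.  The norms multiply.  The degree
and the size are at most $n$ when $q=\lfloor c'\sqrt{\log n}\rfloor$ and
$c'$ is small.
\end{proof}

Let $M_d(N)$ be the least constant $M$ such that the closed polydisk is an
$M$-spectral set for every $d$-tuple of commuting contractive $N\times N$
matrices; here the degree of the polynomials is unrestricted.  Let $H_d(n)$
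be defined like $C_d(n)$, but with homogeneous polynomials of degree $n$.

\begin{corollary}\label{C:matrices}
Let $\eta>0$.  With constants depending on $d$ and $\eta$, and for
$N,n\ge2$,
\begin{align*}
 (\log N)^{\max(1/4,\,d-10-\eta)}&\lesssim M_d(N)\lesssim(\log N)^d
 &&(d\ge3),\\
 (\log n)^{\max(1/4,\,d-11-\eta)}&\lesssim H_d(n)\lesssim(\log n)^{d-3}
 &&(d\ge4).
\end{align*}
\end{corollary}

\begin{proof}
The upper bounds are due to Daher (see \cite[Corollary 4.21]{Pisier}) and
Hartz \cite[Theorem 1.1]{Hartz} respectively.  The first lower bound is
contained in Theorem \ref{T:main}.  For the second, let $p$ have degree at
most $n$ in $d-1$ variables.  The homogeneous polynomial
$z_d^np(z_1/z_d,\dots,z_{d-1}/z_d)$ has the same supremum norm as $p$, and
its value at $(T,I)$ is $p(T)$.  Hence $H_d(n)\ge C_{d-1}(n)$.
\end{proof}

We return to the decomposition \eqref{Agler}.  For $s>0$ let $\cA_s$ be the
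Banach space of functions in the polydisk algebra which satisfy
$$
 |f(z)-f(w)|\le C\Big(\log\frac4{\max_j|z_j-w_j|}\Big)^{-s}
 \qquad(z,w\in\overline{\D}{}^{\,d},\ z\ne w).
$$
Its norm is $\|f\|_\infty$ plus the least such $C$.

\begin{corollary}\label{C:smooth}
Let $d\ge3$.  If $s>d-2$, then every $f\in\cA_s$ has a nonzero scalar
multiple with an Agler decomposition.  If
$0<s<\max(d-10,\lfloor d/3\rfloor/4)$, then some $f\in\cA_s$ has no such
multiple.
\end{corollary}

\begin{proof}
By Agler's theorem the question is whether $\|f\|_{\SA}<\infty$.  Let $p_j$
be the Fej\'er mean of $f\in\cA_s$ of order $n=2^{2^j}$ in each variable.
The Fej\'er kernel has mass $O(n^{-1/2})$ outside the
$n^{-1/2}$-neighborhood of the identity, so $\|f-p_j\|_\infty=O(2^{-js})$.
Theorem \ref{T:Hartz} gives $\|p_{j+1}-p_j\|_{\SA}=O(2^{j(d-2-s)})$, which
is summable if $s>d-2$.

Conversely, suppose that $\|f\|_{\SA}<\infty$ for all $f\in\cA_s$.  Apply
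the uniform boundedness principle to the maps $f\mapsto f(T)$, where $T$
runs over the tuples of commuting strict contractions.  It gives
$\|f\|_{\SA}\le C\|f\|_{\cA_s}$.  By Bernstein's inequality, a polynomial
$p$ of degree at most $n$ satisfies
$$
 |p(z)-p(w)|\le\min\big(2,\,dn\max_j|z_j-w_j|\big)\|p\|_\infty,
$$
so that $\|p\|_{\cA_s}=O((\log n)^s)\|p\|_\infty$.  Thus
$C_d(n)=O((\log n)^s)$, which contradicts Theorem \ref{T:main} in the stated
range of $s$.
\end{proof}

\begin{remark}\label{R:exact}
Let $\gamma_d=\liminf_{n\to\infty}\log C_d(n)/\log\log n$.  The inductive
step in the proof of \cite[Proposition 3.1]{Hartz} shows that
$C_{d+1}(n)\lesssim(\log n)\,C_d(n)$, so $d-\gamma_d$ is nondecreasing in
$d$.  By Theorems \ref{T:Hartz} and \ref{T:main} it converges to a limit in
$[2,10]$.  In particular $\gamma_{d+1}-\gamma_d\to1$: in high dimension each
further contraction costs essentially a full factor $\log n$.  We have not
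determined this limit, nor $\gamma_d$ for any single $d\ge3$.  For three
contractions the results above give $\frac14\le\gamma_3\le1$.
\end{remark}

\end{document}
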